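\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bS}{\mathbf S}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sT}{\mathsf T}
\newcommand{\sI}{\mathsf I}
\newcommand{\sS}{\mathsf S}
\newcommand{\sg}{\mathsf g}
\newcommand{\uG}{\underline G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
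\newcommand{\one}{\mathbf 1}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\Op}{O_{\preccurlyeq}}
\newcommand{\OP}{O_{\mathbb P}}
\newcommand{\oP}{o_{\mathbb P}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{The critical window for Gaussian eigenvalue fluctuations\\ of Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a bounded additive term, the degree at which the extreme eigenvalues of the Erd\H{o}s--R\'enyi graph $\mathcal G(N,d/N)$ cease to be Gaussian. The threshold is $d_*=(\log N-\frac12\log\log N)/(\log 4-1)$. If $d-d_*\to\infty$ and $d\le N^\delta$, then all nontrivial eigenvalues arise from deterministic locations by one Gaussian dilation, up to an error of the optimal order $1/(d\sqrt N)$. In the window $d=d_*+O(1)$ the law of the second largest eigenvalue is an explicit mixture: it is Gaussian on the scale $(Nd)^{-1/2}$ with a probability strictly between $0$ and $1$, and is otherwise an outlier on the scale $d^{-2}$. We also find its law below the window. This connects the Gaussian regime of He and Knowles to the Poisson regime of Alt, Ducatez and Knowles.
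\end{abstract}

\section{Introduction and main results}

Let $\cA$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph $\mathcal G(N,p)$. It is symmetric, and its entries above the diagonal are independent Bernoulli variables with parameter $p$. The diagonal entries may be zero, or further independent Bernoulli variables with parameter $p$; our results hold under both conventions. We set
\[
d:=Np,\qquad A:=\frac{\cA}{\sqrt d},\qquad D_x:=\sum_{v\ne x}\cA_{xv},\qquad \cZ:=\frac1{Nd}\sum_xD_x-1,
\]
and denote the eigenvalues of $A$ by $\lambda_1\le\dots\le\lambda_N$. The Perron--Frobenius eigenvalue $\lambda_N$ is close to $\sqrt d$, and we call the others nontrivial. The variable $\cZ$ is the relative fluctuation of the number of edges, and in the sparse regime $\sqrt{Nd/2}\,\cZ$ is asymptotically standard normal.

The eigenvalue $\lambda_{N-1}$ has Tracy--Widom fluctuations for $d\ge N^{1/3+c}$ \cite{EKYY,LS}. Huang, Landon and Yau \cite{HLY} discovered that below $N^{1/3}$ these are overtaken by the fluctuations of $\cZ$. He and Knowles \cite{HK} then proved that for $d=N^{2\beta}$ with fixed $\beta\in(0,1/6)$ there is $c>0$ such that, with probability at least $1-N^{-D}$ for any fixed $D$,
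\begin{equation}\label{HK}
\max_{i\le N-1}\Big|\lambda_i-\E\lambda_i-\frac{\gamma_{\mathrm{sc},i}}2\cZ\Big|\le \frac{N^{-c}}{\sqrt{Nd}}\,.
\end{equation}
Here $\gamma_{\mathrm{sc},i}$ is the $i$th $N$-quantile of the semicircle law; the bulk case is due to He \cite{He}. For polynomially large $d$, Lee \cite{Lee} found the higher order corrections to \eqref{HK}, and Huang and Yau \cite{HY} recovered the Tracy--Widom law after subtracting them.

For logarithmic $d$ the large degrees come into play. Let $b_*:=1/(\log4-1)$. If $d/\log N\to b$, then $\lambda_{N-1}\to2$ exactly when $b\ge b_*$ \cite{ADK1,TY}. Alt, Ducatez and Knowles \cite{ADK4} showed that the extreme eigenvalues have Poisson statistics for
\begin{equation}\label{ADKrange}
(\log\log N)^{4+c}\le d\le\big(b_*-(\log N)^{-\xi}\big)\log N,
\end{equation}
where $c>0$ and the small exponent $\xi>0$ are constant. In the bulk, the local statistics have recently been identified for subpolynomial $d$ \cite{HeK,BCHHK}. None of these works describes the passage from Poisson to Gaussian fluctuations at the edge.

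In this paper we describe this passage. We assume throughout that
\begin{equation}\label{range}
(b_*-o(1))\log N\le d\le N^\delta,
\end{equation}
where $\delta>0$ is a small absolute constant, and we define
\[
d_*:=b_*\Big(\log N-\frac12\log\log N\Big),\qquad \sigma:=\frac1{d\sqrt N}\,.
\]
In Lemma \ref{lem:rho} we introduce a deterministic symmetric probability measure $\varrho$, depending only on $d$. Its support $[-L,L]$ and its $N$-quantiles $\gamma_i$ satisfy
\[
L=2+\frac1d+O(d^{-2}),\qquad \gamma_i=\gamma_{\mathrm{sc},i}+O(1/d).
\]
We write $X=\OP(Y)$ if $X/Y$ is tight, and $X=\oP(Y)$ if $X/Y\to0$ in probability.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ such that the following holds under \eqref{range}.
\begin{enumerate}
\item[(i)] If $d-d_*\to\infty$ then
\begin{equation}\label{main}
\max_{i\le N-1}\Big|\lambda_i-\gamma_i\Big(1+\frac\cZ2\Big)\Big|=\OP(\sigma).
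\end{equation}
In particular, $\sqrt{Nd/2}\,(\lambda_{N-1}-L)$ converges in law to $\mathcal N(0,1)$.
\item[(ii)] If $d-d_*$ is bounded above, then no affine rescaling of $\lambda_{N-1}$ converges in law to $\mathcal N(0,1)$.
\item[(iii)] In all cases, \eqref{main} holds with $\lambda_i$ replaced by $\tilde\lambda_i$, the point nearest to $\lambda_i$ in the interval $(1+\cZ/2)[-L,L]$.
\end{enumerate}
\end{theorem}

The error $\sigma$ is smaller than $\cZ$ by a factor $\sqrt d$, and it cannot be replaced by $\oP(\sigma)$; see Remark \ref{rem:opt}. The eigenvalues that leave the interval in (iii) are described by the variables
\[
X_x:=\frac1d\sum_{v\ne x}\cA_{xv}(D_v-1)-2d-4 .
\]
Let $X_{(1)}\ge X_{(2)}\ge\cdots$ be their ordered values, and set
\[
\Theta(y):=\frac{2+y_+}{\sqrt{1+y_+}}-2=\frac{y_+^2}4+O(y_+^3).
\]

\begin{theorem}\label{thm:out}
Assume \eqref{range}. For fixed $k\ge1$ and $\eps'>0$ we have
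\[
\Theta\Big(\frac{X_{(k)}-\eps'}d\Big)-\OP(\sigma)\le\lambda_{N-k}-L-\cZ\le\Theta\Big(\frac{X_{(k)}+\eps'}d\Big)+\OP(\sigma).
\]
The same bounds hold with $-\lambda_k$ in place of $\lambda_{N-k}$.
\end{theorem}

Thus a vertex creates a pair of outliers when it starts more than $2d^2+4d+o(d)$ non-backtracking walks of length two. The points $X_x$ are asymptotically Poisson and independent of $\cZ$ (Lemma \ref{lem:X}), which gives the following law. Let $\Phi$ be the standard normal distribution function, and
\[
\mathcal I(t):=N\sum_{k\ge0}\e^{-d}\frac{d^k}{k!}\,\Phi\Big(\frac{k-2d-4-t}{\sqrt2}\Big).
\]

\begin{corollary}\label{cor}
Assume \eqref{range}. For fixed $s\in\mathbb R$, and for any $t=t_N$ bounded below by a positive constant,
\begin{align*}
\P\big(\sqrt{Nd/2}\,(\lambda_{N-1}-L)\le s\big)&=\e^{-\mathcal I(0)}\,\Phi(s)+o(1),\\
\P\big(\lambda_{N-1}\le L+\Theta(t/d)\big)&=\e^{-\mathcal I(t)}+o(1).
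\end{align*}
\end{corollary}

In the critical window $d=d_*+O(1)$, Stirling's formula gives for bounded $t$
\[
\mathcal I(t)=\frac{\e^{-(d-d_*)/b_*}}{\sqrt{4\pi b_*}}\sum_{j\in\mathbb Z-2d}2^{-j}\,\Phi\Big(\frac{j-4-t}{\sqrt2}\Big)+o(1).
\]
So $\lambda_{N-1}$ is Gaussian with probability $\e^{-\mathcal I(0)}$, and otherwise $\lambda_{N-1}-L$ is close to $X_{(1)}^2/(4d^2)$.

\begin{remark}
Unlike \eqref{HK}, our estimates hold only in probability. This is unavoidable, since the probability of an outlier can tend to zero arbitrarily slowly in Theorem \ref{thm:main}(i). These rare outliers are also the reason why we centre by $\gamma_i$ and not by $\E\lambda_i$. We do not treat the general class of sparse matrices in \cite{HK}.
\end{remark}

The range \eqref{range} overlaps \eqref{ADKrange} at its lower end and the range of \eqref{HK} at its upper end. The edge fluctuations are therefore Poisson below $d_*$, mixed at $d_*+O(1)$, Gaussian between $d_*$ and $N^{1/3}$, and Tracy--Widom above $N^{1/3}$.

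Our proof uses several ideas from earlier work. The self-consistent equation at the edge, and the separate estimate of its imaginary part, follow the strategy of \cite{LS,HLY,HK}. The role of the second neighbourhood, and the form of the Poisson intensity, were found in \cite{ADK4}. Our a priori local law adapts the typical vertex argument of \cite{ADK2,ADK3}. The main new step is to replace the expansion in $1/d$ by a contraction argument for the empirical law of the diagonal Green's function entries, controlled by second moments only.

Section \ref{sec:pre} contains notation and basic estimates, and Section \ref{sec:outline} explains the strategy. In Sections \ref{sec:rig} and \ref{sec:out} we prove the main results from three propositions, which are established in Sections \ref{sec:sce}--\ref{sec:exp}. The a priori local law is proved in Section \ref{sec:apriori}, and $\varrho$ is constructed in Appendix \ref{app}.

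\section{Preliminaries}\label{sec:pre}

\subsection{Conventions}
We write $X\lesssim Y$ for $X=O(Y)$, and $\|\cdot\|_\ell$ for the norm of $L^\ell(\P)$. An event has \emph{high probability} if its probability tends to one. It has \emph{very high probability} if its probability is at least $1-N^{-D}$ for every fixed $D$ and large $N$. Implicit constants in a bound holding with very high probability may depend on $D$, and $X=o(1)$ in such a bound means $|X|\le\eps'$ for every fixed $\eps'>0$.

We write $X\pl Y$ or $X=\Op(Y)$ if $|X|\le N^{C\delta}Y$ for an absolute constant $C$, which does not depend on $\delta$ or $D$. Finitely many such $C$ occur, and we take $\delta$ so small that $C\delta<10^{-3}$ for all of them. Note that $d\pl1$. Our random variables are bounded by powers of $N$, so that very high probability bounds may be used inside expectations and conditional expectations.

Let $\E_x$ and $\P_x$ denote integration over the $x$th row and column of $\cA$, and $Q_x:=1-\E_x$. Sums $\sum_v\cA_{xv}(\cdots)$ exclude $v=x$. We always write $z=E+\ii\eta$. The Stieltjes transform of the semicircle law is $m=m(z)$; it satisfies $m+1/m=-z$ and $|m|\le1$.

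By \cite[Theorem 5.2]{LR}, if $d\ge\log N$ then $\|\cA-\E\cA\|\lesssim\sqrt d$ with high probability. Hence there is a constant $C_0\ge10$ such that $|\lambda_i|\le C_0$ for all $i\le N-1$ with high probability. We use the domains
\[
\bS_0:=\{|E|\le C_0+10,\ N^{-1+10\delta}\le\eta\le10\},\qquad \bS:=\{|E|\le C_0+5,\ N^{-2/3}\le\eta\le3\}.
\]

We shall use the following Chernoff bound. Let $Y$ be a binomial or Poisson sum of terms with values in $[0,C]$. Then
\begin{equation}\label{chernoff}
\P(Y\ge td)\le\big(\e\,\E Y/(td)\big)^{td/C}.
\end{equation}

\subsection{Pruning}
Set $\beta_x:=D_x/d-1$. The upper and lower tails of the Poisson distribution at $2d$ and $0$ have exponential rates $d/b_*$ and $d$. By \eqref{range} we can therefore fix a small $\eps=\eps(\delta)>0$ such that
\begin{equation}\label{tail}
\P\big(|Y/d-1|>1-11\eps\big)\le N^{-1+\delta}
\end{equation}
for any binomial or Poisson variable $Y$ with mean $d+o(1)$. Let
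\[
\cB(j):=\{x:|\beta_x|>1-j\eps\text{ or }\cA_{xx}=1\},\qquad \cB:=\cB(8),\qquad\cB_+:=\cB(9).
\]
Vertices outside $\cB$ are \emph{good}. A vertex is \emph{regular} if neither it nor any of its neighbours lies in $\cB_+$.

Let $H$ be the restriction of $A$ to the good vertices. We define $G:=(H-z)^{-1}$, and extend it to an $N\times N$ matrix by $G_{xy}:=m\one_{x=y}$ if $x$ or $y$ lies in $\cB$. Then $\uG:=N^{-1}\operatorname{Tr}G$ is the Stieltjes transform of a probability measure. We parametrize the diagonal entries as
\[
G_{xx}=g(\xi_x),\qquad g(\xi):=-\frac1{z+m+\xi}=\frac m{1-m\xi}\,.
\]

For a set $U$ of bounded size, a superscript $U$ means that a quantity, including $\cB$, is computed in the graph with $U$ deleted. In $G^U$ the vertices of $U$ are treated like those of $\cB^U$. Thus $G^U$ is independent of the edges at $U$. All estimates below hold for these graphs with the same proofs.

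If $U$ consists of regular vertices then $\cB^U=\cB$, so that $G^U$ is the Green's function of a minor of $H$. For regular $x$ and $u,v\ne x$, the Schur complement formula therefore gives
\begin{equation}\label{schur}
G_{uv}-G^x_{uv}=\frac{G_{ux}G_{xv}}{G_{xx}},\qquad G_{xu}=-\frac{G_{xx}}{\sqrt d}\sum_v\cA_{xv}G^x_{vu},\qquad \xi_x=s_x+q_x,
\end{equation}
where for any $x$ we define
\[
s_x:=\frac1d\sum_v\cA_{xv}G^x_{vv}-m,\qquad q_x:=\frac1d\sum_{u\ne v}\cA_{xu}\cA_{xv}G^x_{uv}.
\]

\begin{lemma}\label{lem:deg}
With very high probability, $\max_xD_x\lesssim d$, every vertex has $O(1)$ neighbours in $\cB_+$, the number of irregular vertices is $\Op(1)$, and $\P_x(x\text{ is irregular})\pl1/N$ for all $x$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{chernoff}. Fix $k$ vertices and a further vertex $x$, and condition on the edges joining distinct vertices among these $k+1$. By \eqref{tail}, the probability that all $k$ vertices lie in $\cB(10)$ is at most $(2N^{-1+\delta})^k$. Taking $k$ large, we find that with very high probability $|\cB(10)|\le N^{2\delta}$ and $x$ has $O(1)$ neighbours in $\cB(10)$. For the last claim, note that an irregular $x$ lies in $\cB_+$ or has a neighbour in $\cB(10)^x$.
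\end{proof}

\subsection{A priori estimates}
The next result is proved in Section \ref{sec:apriori}.

\begin{proposition}\label{prop:apriori}
With very high probability, for all $z\in\bS_0$,
\[
\max_x|\xi_x|\le1-7\eps,\qquad\frac1N\sum_x|\xi_x|=o(1),\qquad\max_{x\ne y}|G_{xy}|\lesssim\frac1{\sqrt d},\qquad\max_{x\ \mathrm{regular}}|q_x|\lesssim\frac1d .
\]
\end{proposition}

In particular $|G_{xx}|\asymp1$ and $\uG=m+o(1)$. Our control parameters are
\[
I:=\im\uG+\im m,\qquad\vartheta:=\frac1{N\eta},\qquad\Gamma:=I\vartheta .
\]
Since $\im m\gtrsim\eta$, we have $\Gamma\gtrsim1/N$.

\begin{lemma}\label{lem:ward}
With very high probability, the normalized eigenvectors of $H$ with eigenvalue in $[-C_0-10,C_0+10]$ satisfy $\|\mathbf u\|_\infty^2\pl1/N$. Moreover, for $z\in\bS$ and all $x,y$,
\[
|\im G_{xy}|\pl I,\quad\frac1N\sum_v|G_{xv}|^2\pl\Gamma,\quad\frac1N\sum_v|G_{vv}-G^y_{vv}|\pl\Gamma,\quad I^y\asymp I,\quad\E_x|q_x|^2\pl\Gamma .
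\]
\end{lemma}
\begin{proof}
The eigenvector bound follows from $\im G_{xx}\lesssim1$ at $\eta=N^{-1+10\delta}$. By spectral decomposition it implies $|\im G_{xy}|\pl I$, since the remaining eigenvalues contribute $O(\eta)$. The second bound is then the Ward identity $\sum_v|G_{xv}|^2\le\im G_{xx}/\eta$.

Let $V$ and $V'$ be the index sets of $H$ and $H^y$. For $v\in V\cap V'$ the resolvent identity reads
\[
G_{vv}-G^y_{vv}=\sum_{a\in V,\,b\in V'\setminus V}G_{va}A_{ab}G^y_{bv}-\sum_{a\in V\setminus V',\,b\in V'}G_{va}A_{ab}G^y_{bv}.
\]
As $|V\triangle V'|\le D_y+1$, only $O(d^2)$ pairs $(a,b)$ contribute. The Cauchy--Schwarz inequality gives $N^{-1}\sum_v|G_{vv}-G^y_{vv}|\pl\vartheta\sqrt{II^y}$. Since $\vartheta\le N^{-1/3}$, this implies $I^y\asymp I$ and the third bound. Finally, $|q_x|^2\le d^{-2}D_x^2\sum_{u\ne v}\cA_{xu}\cA_{xv}|G^x_{uv}|^2$, which gives the last bound.
\end{proof}

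We use fluctuation averaging (see for instance \cite{EKY}) only in the following elementary form.

\begin{lemma}\label{lem:avg}
Let $Y_x$ and $Y_x^y$ be random variables with $\E_yY_x^y=Y_x^y$. Then
\[
\Big\|\frac1N\sum_xQ_xY_x\Big\|_2^2\le\frac1{N^2}\sum_{x,y}\|Y_x-Y_x^y\|_2^2 .
\]
\end{lemma}
\begin{proof}
The $Q_x$ are commuting orthogonal projections. Hence $|\langle Q_xY_x,Q_yY_y\rangle|\le\|Q_yY_x\|_2\|Q_xY_y\|_2$, and $\|Q_yY_x\|_2\le\|Y_x-Y_x^y\|_2$.
\end{proof}

\subsection{The deterministic measure}
We use a truncated form of the cavity equation on the Poisson Galton--Watson tree \cite{AAT,BL}. Let $\mathcal H$ be the real Hilbert space of odd power series $s(w)=\sum_ks_kw^k$ with real coefficients and norm $\|s\|^2=\sum_kk^2s_k^2(1+\eps)^{2k}$. Let $\Pi$ be the nearest point projection onto the closed convex set
\[
\mathcal C:=\Big\{s\in\mathcal H:\|s\|\le2,\ \sup_{|w|\le1+\eps}|s(w)|\le1-6\eps\Big\}.
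\]
The next two lemmas are proved in Appendix \ref{app}.

\begin{lemma}\label{lem:fix}
There is a bounded random element $\sg$ of $\mathcal H$ such that
\begin{equation}\label{rde}
\sg(w)\overset{\mathrm d}=-\frac{w}{1+w\,(\Pi\sS)(w)},\qquad\sS:=\frac1d\sum_{j=1}^{\mathsf D}\sg_j-\E\sg ,
\end{equation}
where $\mathsf D$ is Poisson with mean $d$ and the $\sg_j$ are independent copies of $\sg$. We have $\E\|\sg+w\|^2\lesssim1/d$ and $\P(\sS\notin\mathcal C)\pl1/N$. The functions $M(\zeta):=\E\sg(1/\zeta)$ and $J(\zeta):=\zeta-M(\zeta)$ satisfy
\begin{equation}\label{J}
J(\zeta)=\zeta+\frac1\zeta+\frac1{d\zeta^5}+O(d^{-2})\qquad\text{for }|\zeta|>\frac1{1+\eps}.
\end{equation}
\end{lemma}

By Cauchy's estimates, \eqref{J} may be differentiated in $|\zeta|\ge1-\eps/2$. In this region $J'$ has exactly two zeros $\pm\zeta_*$, where $\zeta_*=1+\frac5{2d}+O(d^{-2})$. We define
\[
L:=J(\zeta_*)=2+\frac1d+O(d^{-2}),\qquad\kappa:=\big||E|-L\big| .
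\]

\begin{lemma}\label{lem:rho}
There is a symmetric probability measure $\varrho$ on $[-L,L]$, with density comparable to $\sqrt{L^2-E^2}$, whose Stieltjes transform $m_0$ satisfies $m_0=M(z+m_0)$. We have $\gamma_i=\gamma_{\mathrm{sc},i}+O(1/d)$. For bounded $z$,
\[
|m_0-m|\lesssim d^{-1/2},\qquad|J'(z+m_0)|\asymp\sqrt{\kappa+\eta}\,.
\]
Moreover, there is a constant $c>0$ with the following property. Fix $|E|\le C_0+5$, and let $u(\eta)$ be continuous on an interval $[\eta_0,\eta_1]$ with $1\le\eta_1\le3$. Suppose that $|u-m_0|\le c$ and $|J(z+u)-z|\le\varphi(\eta)$ on this interval, with $\varphi$ nonincreasing. Then
\begin{equation}\label{stab}
|u-m_0|\lesssim\frac{\varphi}{\sqrt{\kappa+\eta+\varphi}}\,.
\end{equation}
\end{lemma}

The form of the density implies that $m_0$ is H\"older continuous with exponent $1/2$, that $\im m_0\lesssim\sqrt{\kappa+\eta}$, and that $\im m_0\lesssim\eta/\sqrt{\kappa+\eta}$ for $|E|\ge L$. Our central object is
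\[
P:=J(\zeta)-z=\uG-M(\zeta),\qquad\zeta:=z+\uG .
\]
It is defined on the very high probability event that $|\uG-m|\le\eps/8$ throughout $\bS$, and we set $P:=0$ off this event.

\section{Outline of the proof}\label{sec:outline}

The set $\cB$ contains every vertex that can create an outlier, and it has only $\Op(1)$ elements. We first prove rigidity for $H$, and then restore $\cB$ by a Schur complement.

To identify the fluctuations we must locate the edge of $H$ to within $o((Nd)^{-1/2})$. For logarithmic $d$, no finite order in $1/d$ reaches this accuracy. We instead show that the empirical law of the $\xi_x$ approximately solves \eqref{rde}. Once the mean $\uG$ is fixed, this equation is a contraction with constant $O(1/d)$. Hence $P$ is controlled by averages $N^{-1}\sum_xQ_x\phi(\xi_x)$ and their off-diagonal analogues. These are used in two ways.

\begin{enumerate}
\item A local expansion shows that $P=m_0^3\cZ+\OP(\sigma)$. The first term is removed by dilating the spectrum by $1+\cZ/2$, and this gives rigidity of the counting function.
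\item The same averages, multiplied by a cutoff in $\uG$, show that $\im P$ is much smaller than $P$. Iterating over nested cutoffs turns second moment bounds into very high probability bounds. This excludes eigenvalues of $H$ beyond the edge.
\end{enumerate}

When $\cB$ is restored, the Schur complement at an energy $L+\Theta(t/d)$ is almost diagonal, with entries close to $(X_x-t)/d$. Counting its positive eigenvalues gives Theorem \ref{thm:out}.

\section{Proof of Theorem \ref{thm:main}(iii)}\label{sec:rig}

We rely on three propositions. The first and third are proved in Section \ref{sec:cut}, and the second in Section \ref{sec:exp}.

\begin{proposition}\label{prop:weak}
With very high probability, $|\uG-m_0|\lesssim N^{-1/16}$ for all $z\in\bS$.
\end{proposition}

Since $L\ge2$ we have $\im m\lesssim\sqrt{\kappa+\eta}$. Hence, with very high probability,
\[
\Gamma\lesssim\Upsilon:=\frac{\sqrt{\kappa+\eta}+N^{-1/16}}{N\eta}\,.
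\]

\begin{proposition}\label{prop:exp}
There is a random variable $\cZ_2$, not depending on $z$, with $\|\cZ_2\|_2\lesssim\sigma$, such that $R:=P-m_0^3\cZ-m_0^5\cZ_2$ satisfies
\[
\|R\|_2\lesssim\sigma d^{-1/2}+\Op(\Upsilon)
\]
uniformly for $z\in\bS$. Moreover, $\|G_{xx}-m_0-m_0^3\beta_x\|_4\lesssim1/d$.
\end{proposition}

\begin{proposition}\label{prop:im}
There is a constant $c>0$ such that, with very high probability, the following holds for all $z\in\bS$ with $|E|\ge2+\frac1{2d}$ and $\eta\le N^{-1/2}$. If $\omega:=|J'(\zeta)|\ge N^{-3/10}$ and $\im\uG\le c\,\omega$, then
\[
\im\uG\le\frac{8\eta}\omega+\frac1{2N\eta}\,.
\]
\end{proposition}

\subsection{Removing the dilation}
Set $\alpha:=1+\cZ/2$ and $\hat G(z):=\alpha\uG(\alpha z)$. With high probability $|\cZ|\le N^{-1/2}/10$, and we assume this from now on. A Taylor expansion gives
\[
J(z+\hat G(z))-z=P+\frac\cZ2\big(\uG-M'(\zeta)(\uG-\alpha z)\big)+O(\cZ^2),
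\]
where the right-hand side is evaluated at $\alpha z$. Up to errors $O(1/d)$ we have $\uG=m_0$, $M'(\zeta)=m_0^2$ and $\alpha z=-m_0-1/m_0$. The bracket is therefore $-2m_0^3+O(1/d)$, and
\begin{equation}\label{hatP}
J(z+\hat G(z))-z=(R+m_0^5\cZ_2)(\alpha z)+O(|\cZ|/d).
\end{equation}

To bound $R$ uniformly, let $\kappa_1:=(\kappa-N^{-1/2})_+$ and $\mathsf w:=(\eta/(\kappa_1+\eta))^{2/3}$. For $\eta\ge\sigma/4$ and integration over $|E|\le C_0+5$,
\[
\int\mathsf w^2\dd E\lesssim\eta+N^{-1/2},\qquad\int\mathsf w^2\Upsilon^2\dd E\pl\frac{\eta^{4/3}+\eta N^{-1/8}}{(N\eta)^2}\,.
\]
Since $N^{-1/2}=d\sigma$ and $\log N\lesssim d$, Proposition \ref{prop:exp} gives
\[
\E\int_{\bS\cap\{\eta\ge\sigma/4\}}\mathsf w^2|R|^2\,\frac{\mathrm dE\dd\eta}{\eta^2}\lesssim\frac{\sigma^2}d(\log N+d)+\Op(N^{-9/8})\lesssim\sigma^2 .
\]
The function $R$ is holomorphic, and $\mathsf w$ varies by a bounded factor on the disc of radius $\eta/2$ around $z$. By the mean value inequality, this integral controls the supremum of $\mathsf w^2|R|^2$. Also $\kappa_1(\alpha z)\lesssim\kappa(z)$. By \eqref{hatP}, the event that
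\[
|J(z+\hat G(z))-z|\le K\sigma\Big(\frac{\kappa+\eta}\eta\Big)^{2/3}\qquad\text{for all }|E|\le C_0+1,\ \sigma\le\eta\le1
\]
thus has probability arbitrarily close to one when the constant $K$ is large. We work on this event, intersected with the high probability events above. By \eqref{stab}, in the same domain,
\begin{equation}\label{law}
|\hat G-m_0|\lesssim K\sigma\,(\kappa+\eta)^{1/6}\eta^{-2/3}.
\end{equation}

\subsection{No eigenvalues beyond the edge}
Let $K'$ be a large constant depending on $K$, and let $E=\alpha(L+\varkappa)$ with $K'\sigma\le\varkappa\le C_0-1$. Apply \eqref{law} at $L+\varkappa+\ii\sigma$, and use Lemma \ref{lem:rho}. We find that at $z=E+\ii\alpha\sigma$,
\[
|J'(\zeta)|\asymp\sqrt\varkappa,\qquad\im\uG\lesssim K(\sigma/\varkappa)^{1/3}\sqrt\varkappa .
\]
Now decrease $\eta$ from $\alpha\sigma$ to $N^{-2/3}$. As long as $\uG$ stays within $c'\sqrt\varkappa$ of its initial value, for a small constant $c'$, Proposition \ref{prop:im} applies and yields
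\begin{equation}\label{imG}
\im\uG(E+\ii\eta)\le\frac{C\eta}{\sqrt\varkappa}+\frac1{2N\eta}\,.
\end{equation}
Since $|\partial_\eta\uG|\le\im\uG/\eta$, the total displacement of $\uG$ is at most $C\sigma/\sqrt\varkappa+N^{-1/3}$, which is less than $c'\sqrt\varkappa$. By continuity, \eqref{imG} holds down to $\eta=N^{-2/3}$. There its right-hand side is less than $1/(N\eta)$, so $E$ is not an eigenvalue of $H$.

The same argument applies at the left edge. By interlacing, all eigenvalues of $H$ but the largest lie in $[-C_0,C_0]$. The largest is at least $c\sqrt d$, as one sees by testing with the constant vector. We conclude that
\begin{equation}\label{edge}
\text{all eigenvalues of $H$ except the largest have modulus less than }\alpha(L+K'\sigma).
\end{equation}

\subsection{The counting function}
Let $\hat\varrho$ be the measure with Stieltjes transform $\hat G$. We use a formula of Pleijel \cite{Ple}. Let $z_j=E_j+\ii\sigma$ with $E_1<E_2$, and put $f:=\hat G-m_0$. Then
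\[
(\hat\varrho-\varrho)([E_1,E_2])=\frac1\pi\im\int_{z_1}^{z_2}f\dd z+O\Big(\sigma\sum_{j=1,2}\big(|f(z_j)|+\im m_0(z_j)\big)\Big).
\]
This follows by integrating $\frac\pi2\operatorname{sgn}s-\arctan s=\frac s{1+s^2}+O(\frac1{1+s^2})$, with $s=(x-E_j)/\sigma$, against both measures.

Take $E_1=L-\varkappa$ and $E_2=L+\varkappa$ with $K'\sigma\le\varkappa\le L$. Integrate along two vertical segments and a horizontal one at height $\min\{\varkappa,1\}$. By \eqref{law}, every term is $O(K\sigma\sqrt\varkappa)$. By \eqref{edge}, $\hat\varrho$ has mass $1/N$ to the right of $E_2$. By interlacing, the distribution functions of $\hat\varrho$ and of the eigenvalues of $A/\alpha$ differ by $O(|\cB|/N)=\Op(1/N)$, which is smaller than $\sigma^{3/2}$. Treating the left half in the same way, we obtain
\begin{equation}\label{count}
\Big|\frac1N\#\{i:\lambda_i\le\alpha E\}-\varrho([-L,E])\Big|\lesssim K\sigma\sqrt{L^2-E^2}\qquad\text{for }|E|\le L-K'\sigma .
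\end{equation}
The density of $\varrho$ is comparable to the concave function $\sqrt{L^2-E^2}$. So the $\varrho$-mass between $\gamma_i$ and $E$ is at least $c|E-\gamma_i|\sqrt{L^2-E^2}$. Comparing this with \eqref{count} shows that $|\tilde\lambda_i/\alpha-\gamma_i|\lesssim(K+K')\sigma$ for all $i$. This proves Theorem \ref{thm:main}(iii).

\begin{remark}\label{rem:opt}
The error is of optimal order. Suppose that $\max_i|\tilde\lambda_i-\alpha\gamma_i|=\oP(\sigma)$ along a subsequence. By \eqref{count}, only a fraction $\OP(\sigma^{3/2})$ of the indices have $\lambda_i\ne\tilde\lambda_i$. Hence $\hat G(\ii)-m_0(\ii)=\oP(\sigma)$. Near $z=\ii$ we have $R=\oP(\sigma)$ uniformly, so \eqref{hatP} gives $\cZ_2=\oP(\sigma)$. However, the sum in \eqref{Z2} below has variance $(8+o(1))\sigma^2$. Its fourth moment is $O(\sigma^4)$, because the contributing graphs have at most two components and four edges. This contradicts the Paley--Zygmund inequality.
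\end{remark}

\section{Proof of Theorem \ref{thm:out} and its consequences}\label{sec:out}

\subsection{The largest degrees}
Let $\Delta$ be the least integer $k\ge2d$ with $N\P(D_x=k)\le1$. We set
\[
\theta:=N\P(D_x=\Delta),\qquad t_*:=\Delta-2d-4,\qquad n_x:=\sum_v\cA_{xv}\beta^x_v ,
\]
so that $X_x-t_*=D_x-\Delta+n_x$. By \eqref{range}, $\Delta=(2+o(1))d$. Comparing consecutive binomial probabilities gives
\begin{equation}\label{geom}
N\P(D_x=\Delta+j)=(1+o(1))\,\theta\,2^{-j}\ \text{ for fixed }j,\qquad N\P(D_x=\Delta+j)\le\theta\max\{3^{-j},(3/5)^{j}\}.
\end{equation}
Stirling's formula gives $N\P(D_x=\lceil2d\rceil)\asymp Nd^{-1/2}\e^{-d/b_*}$. Hence there are three regimes.
\begin{itemize}
\item If $d-d_*\to\infty$, then $t_*=O(1)$ and $\theta\to0$.
\item If $d-d_*=O(1)$, then $t_*=O(1)$ and $\theta\asymp1$.
\item If $d-d_*\to-\infty$, then $t_*\to\infty$ and $1/3\le\theta\le1$.
\end{itemize}
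By passing to subsequences, we may assume that we are in one of these regimes, that $\theta\to\theta_\infty$, and that $t_*$ converges in $(-\infty,\infty]$.

\begin{lemma}\label{lem:X}
\begin{enumerate}
\item[(i)] Uniformly in $x$, we have $D_x\le\Delta+\OP(1)$ and $|n_x|\le\frac12|D_x-\Delta|+\OP(1)$.
\item[(ii)] Let $f_v^x$, $v\ne x$, be real and independent of the edges at $x$. Suppose that with high probability, for all $x\in\cB$, they are uniformly bounded, their average over $v$ is $O(d^{-2})$, and their mean square over $v$ is $o(1/d)$. Then $\sum_v\cA_{xv}f^x_v=\oP(1)(1+|D_x-\Delta|)$ uniformly in $x\in\cB$.
\item[(iii)] On every half-line $[-K,\infty)$, the points $X_x-t_*$ converge in law to a Poisson process with intensity $\theta_\infty\sum_{j\in\mathbb Z}2^{-j}\mathcal N(j,2)$. The convergence is joint with that of $\sqrt{Nd/2}\,\cZ$ to an independent standard normal variable.
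\end{enumerate}
\end{lemma}
\begin{proof}
The bound on $D_x$ follows from \eqref{geom}. In particular we may assume that all degrees are at most $3d$. Condition on the graph without $x$ and on $D_x=k\le3d$. The neighbours of $x$ then form a uniform $k$-subset. By \cite[Theorem 4]{Hoe}, exponential moments of a sum sampled without replacement are bounded by those for sampling with replacement. Suppose that the $f^x_v$ are bounded, with average $O(d^{-2})$ and mean square at most $\varsigma/d$. Then for fixed $\lambda>0$ the conditional probability of $|\sum_v\cA_{xv}f_v^x|>t$ is at most $3\exp(C_\lambda\varsigma-\lambda t)$.

For (i) we take $f^x_v=\beta_v^x$, for which $\varsigma=\OP(1)$ uniformly in $x$. We choose $\lambda=4$ and $t=K+|k-\Delta|/2$, and sum over $x$ and $k$ using \eqref{geom}. The result tends to zero as $K\to\infty$. For (ii) we choose $t=\eps'(1+|k-\Delta|)$ and let $\lambda$ be arbitrarily large.

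By (i), the points in $[-K,\infty)$ come from vertices with $D_x=\Delta+\OP(1)$. It therefore suffices to find the factorial moments of the marked points $(D_x-\Delta,n_x)$ with bounded first coordinate. For distinct $x_1,\dots,x_l$ and fixed $j_1,\dots,j_l$,
\[
N^l\,\P(D_{x_i}=\Delta+j_i\text{ for all }i)\longrightarrow\prod_i\theta_\infty2^{-j_i}.
\]
Condition on this event. With probability $1-o(1)$, the closed neighbourhoods of the $x_i$ are disjoint and span no edges other than those at the $x_i$. Then $d(n_{x_i}+D_{x_i})$ is the number of edges leaving the $i$th neighbourhood. These numbers are independent binomials with mean $dD_{x_i}+o(1)$ and variance $(2+o(1))d^2$. So the $n_{x_i}$ are asymptotically independent with law $\mathcal N(0,2)$. They involve $\OP(d^2)$ edges, whose contribution to $\cZ$ is negligible, and the other edges give an independent Gaussian limit for $\cZ$. This proves (iii).
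\end{proof}

\subsection{Restoring the pruned vertices}
We work on the event of Section \ref{sec:rig}, with constants $K$ and $K'$. Let $t\ge0$ be deterministic with $t=t_*+O(1)$, and set
\[
E_0:=L+\Theta(t/d),\qquad E(t):=E_0+L\cZ/2+2K'\sigma .
\]
We claim that for fixed $\eps'>0$, outside an event of probability $o(1)$,
\begin{equation}\label{claim}
\#\{x:X_x>t+\eps'\}\le\#\{i\le N-1:\lambda_i>E(t)\}\le\#\{x:X_x>t-\eps'\}.
\end{equation}
Abbreviate $E=E(t)$. By \eqref{edge}, $H$ has exactly one eigenvalue above $E$. By additivity of inertia, the middle term in \eqref{claim} is the number of positive eigenvalues of the Schur complement
\[
\mathcal S_{xy}:=A_{xy}-E\one_{x=y}-\frac1d\sum_{u,v\notin\cB}\cA_{xu}\cA_{yv}G_{uv}(E),\qquad x,y\in\cB .
\]

\emph{Step 1: a deterministic spectral parameter.} Let $z_0:=E_0+\ii N^{-1/3}$, and let $\mu_j$ be the eigenvalues of $H$. By \eqref{edge} and \eqref{imG} at $\eta=\alpha\sigma$, we have $N^{-1}\sum_j(\mu_j-E)^{-2}\pl N^{1/4}$. Also $|E-z_0|\le2N^{-1/3}$, so that $|\mu_j-E|\le3|\mu_j-z_0|$. The eigenvector bound of Lemma \ref{lem:ward} gives
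\[
|G_{uv}(E)-G_{uv}(z_0)|\pl N^{-1/3}N^{1/4}=N^{-1/12}.
\]

\emph{Step 2: off-diagonal terms.} By \eqref{tail}, with high probability no two distinct vertices of $\cB_+$ are adjacent. On this event $G=G^x=G^{xy}$ for all $x,y\in\cB$. Even after conditioning on a bounded number of edges, $x$ lies in $\cB$ with probability $\Op(1/N)$, and a pair $x\neq y$ does so with probability $\Op(N^{-2})$. Hence, by Lemma \ref{lem:ward}, at $z=z_0$,
\[
\E\sum_{x\ne y\in\cB}\ \sum_{u,v\notin\{x,y\}}\cA_{xu}\cA_{yv}|G^{xy}_{uv}|+\E\sum_{x\in\cB}\sum_{u\ne v}\cA_{xu}\cA_{xv}|G^x_{uv}|\pl N^{-1/3}.
\]
Since $|\cB|\pl1$, we find that with high probability $\mathcal S$ is within $o(1/d)$, in operator norm, of the diagonal matrix with entries
\[
\mathcal S_x:=A_{xx}-E_0-\frac1d\sum_v\cA_{xv}\re G^x_{vv}(z_0).
\]

\emph{Step 3: diagonal terms.} Set $f_v^x:=\re G^x_{vv}(z_0)-m_0(E_0)+\beta_v^x$. We have $m_0(E_0)=-1+o(1)$ and $m_0(z_0)=m_0(E_0)+O(N^{-1/6})$. For $x\in\cB$, the family $f^x$ differs in only $O(d)$ entries from the same family defined in the whole graph. Propositions \ref{prop:weak} and \ref{prop:exp} therefore verify the hypotheses of Lemma \ref{lem:X}(ii). With high probability every vertex with a loop has $D_x\le3d/2$, so that $dA_{xx}=o(|D_x-\Delta|)$. Consequently
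\[
d\,\mathcal S_x=|m_0(E_0)|(D_x-k_0)+n_x+\oP(1)(1+|D_x-\Delta|),\qquad k_0:=\frac{dE_0}{|m_0(E_0)|}.
\]
To compute $k_0$, write $E_0=J(\zeta_1)$ with $\zeta_1=\zeta_*+s$ and $0\le s=o(1)$. By \eqref{J},
\[
E_0-L=\frac{s^2}{1+s}(1+O(1/d))=\Theta(2s+s^2)(1+O(1/d)).
\]
Hence $t=d(2s+s^2)+o(1)$. Since $m_0(E_0)=M(\zeta_1)$, another use of \eqref{J} gives
\[
k_0=d(1+\zeta_1^2)-\zeta_1^{-2}+O(1/d)=2d+4+t+o(1).
\]
By Lemma \ref{lem:X}(i), $|D_x-\Delta|\le2|X_x-t|+\OP(1)$. We arrive at
\[
d\,\mathcal S_x=X_x-t+\oP(1)(1+|X_x-t|)
\]
uniformly in $x\in\cB$. By the same lemma, good vertices have $X_x-t\le-4\eps d+\OP(1)$. This proves \eqref{claim}.

\begin{proof}[Proof of Theorem \ref{thm:out}]
By Lemma \ref{lem:X}, $(X_{(k)})_+=t_*+\OP(1)$. We apply \eqref{claim} to the boundedly many $t\ge0$ in $\eps'\mathbb Z$ that lie within a large constant of $t_*$.

The least such $t\ge X_{(k)}+\eps'$ gives $\lambda_{N-k}\le E(t)$. The largest such $t<X_{(k)}-\eps'$ gives $\lambda_{N-k}>E(t)$. If there is no $t$ of the second kind, we use instead $\lambda_{N-k}\ge\alpha L-\OP(\sigma)$, which follows from Theorem \ref{thm:main}(iii). Since $L\cZ/2=\cZ+\OP(\sigma)$, we obtain the claim with $2\eps'$ in place of $\eps'$.

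At the left edge we replace $E$ by $-E$. Then $H$ has no eigenvalue below $-E$, and $m_0$ and the leading terms of $\mathcal S$ change sign. The proof is otherwise the same.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For fixed $s$, the bounds \eqref{geom} also hold for Poisson probabilities and give
\[
\mathcal I(t_*+s)\to\theta_\infty\sum_{j\in\mathbb Z}2^{-j}\Phi\big((j-s)/\sqrt2\big).
\]
By Lemma \ref{lem:X}(iii) and monotonicity, $\P(X_{(1)}\le t)=\e^{-\mathcal I(t)}+o(1)$ for any $t\ge-1$. The limiting distribution function is continuous, and this event is asymptotically independent of $\cZ$. Both formulas now follow from Theorem \ref{thm:out}, because $\sigma=o((Nd)^{-1/2})$ and $(Nd)^{-1/2}=o(d^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) and (ii)]
If $d-d_*\to\infty$, then $X_{(1)}\to-\infty$ in probability. Theorem \ref{thm:out} shows that $\max_{i\le N-1}|\lambda_i-\tilde\lambda_i|=\OP(\sigma)$, so (i) follows from (iii).

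If $d-d_*=O(1)$, then along our subsequence $4d^2(\lambda_{N-1}-L)$ has a nondegenerate limit with an atom at zero. If $d-d_*\to-\infty$, then $t\mapsto\Theta(t/d)$ is asymptotically affine on bounded intervals around $t_*$. So an affine rescaling of $\lambda_{N-1}$ has the same limit as $X_{(1)}-t_*$, and this limit has an exponential right tail. In both cases (ii) follows from the convergence of types theorem.
\end{proof}

\section{The self-consistent equation}\label{sec:sce}

Throughout this section $z\in\bS$ is deterministic, and all bounds hold with very high probability.

A \emph{test function} is a bounded holomorphic function $\phi$ on $\{|\xi|<1-2\eps\}$, with the supremum norm $\|\phi\|$. It is \emph{real} if its Taylor coefficients are real. Fix a smooth radial cutoff $\chi$, equal to $1$ for $|\xi|\le1-4\eps$ and to $0$ for $|\xi|\ge1-3\eps$. When $\phi$ or $\phi'$ is evaluated at a random point, it is understood to be multiplied by $\chi$.

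For a linear functional $\sF$, let $\|\sF\|$ be its norm, and let $\|\im\sF\|$ be the supremum of $|\im\sF(\phi)|$ over real $\phi$ with $\|\phi\|\le1$. We define
\[
\sF(\phi):=\frac1N\sum_xQ_x\phi(\xi_x),\qquad\sT_u(\phi):=\frac1N\sum_xQ_x[G_{xu}\phi(\xi_x)],\qquad\sT:=\frac1N\sum_u\|\sT_u\| .
\]

\begin{proposition}\label{prop:sce}
With $\mathcal E:=\Gamma+\sT$ we have
\[
|P-\sF(g)|\lesssim\frac{\|\sF\|}d+\Op(\mathcal E),\qquad|\im P|\pl\|\im\sF\|+I\|\sF\|+\mathcal E .
\]
\end{proposition}

\begin{proof}
All estimates in this proof hold on one event, simultaneously for all $\phi$ with $\|\phi\|\le1$. We may therefore apply them to test functions that depend on the graph.

\emph{Step 1: Poisson sums.} We hold the graph fixed, and write $\sE$ for the expectation over auxiliary randomness. Let $\mu_1:=N^{-1}\sum_x\delta_{\xi_x}$, and let $\mu_0$ be the law of $\uG-m+(\Pi\sS)(1/\zeta)$. Both are supported in $|\xi|\le1-5\eps$. By \eqref{rde}, the law of $g(\xi)$ under $\mu_0$ is that of $\sg(1/\zeta)$. Thus $\nu:=\mu_1-\mu_0$ satisfies
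\[
\nu(g)=\uG-M(\zeta)=P .
\]
For $t\in[0,1]$ let $\mu_t:=\mu_0+t\nu$, and
\[
S_t:=\uG-m+\frac1d\sum_jg(\xi^{(j)})-\mu_t(g),
\]
where $(\xi^{(j)})$ is a Poisson process with intensity $d\mu_t$. Let $\one_t$ be the indicator of $|S_t|\le1-5\eps$. We claim that
\begin{equation}\label{St}
\sE(1-\one_t)\pl1/N,\qquad\sE|S_t|=o(1),\qquad\sE|\im S_t|\lesssim I .
\end{equation}
Indeed, $\mu_t(|g-m|)=o(1)$ by Proposition \ref{prop:apriori} and Lemma \ref{lem:fix}. Writing $g=m+(g-m)$, we get the first two bounds from \eqref{tail} and \eqref{chernoff}. The third holds because $\mu_1(|\im g|)=\im\uG$, while $|\im\sg(1/\zeta)|\lesssim\im\zeta\lesssim I$ as $\sg$ has real coefficients. Moreover, Lemma \ref{lem:fix} gives
\begin{equation}\label{mu0}
\mu_0(\phi)=\sE\phi(S_0)+\Op(1/N).
\end{equation}

\emph{Step 2: integrating out one vertex.} We couple the $\cA_{xv}$ with independent Poisson variables of mean $p$, at a cost $\Op(1/N)$ in total variation. By Lemma \ref{lem:ward}, for a bounded Lipschitz function $f$ and a set $V$ of at most two vertices,
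\begin{equation}\label{couple}
\E_x\big[f(s_x)\,\big|\,\cA_{xv}=1\text{ for }v\in V\big]=\sE f\Big(S_1+\frac1d\sum_{v\in V}G^x_{vv}\Big)+\Op(\Gamma).
\end{equation}
Inside $\E_x$ we may use \eqref{schur} at a cost $\Op(1/N)$, by Lemma \ref{lem:deg}. We expand $\phi(\xi_x)=\phi(s_x)+\phi'(s_x)q_x+O(|q_x|^2)$ and apply \eqref{couple}. This gives
\[
\E_x\phi(\xi_x)=\sE\phi(S_1)+\frac d{N^2}\sum_{u\ne v}G^x_{uv}\,\sE\Big[\one_1\phi'\Big(S_1+\frac{G^x_{uu}+G^x_{vv}}d\Big)\Big]+\Op(\Gamma).
\]
If $x$ is regular, then by \eqref{schur} and Lemma \ref{lem:ward} we may replace $G^x$ by $G$ and sum over all $u,v$, with error $\Op(\Gamma)$. For fixed $u$, the expectation is then a test function of $\xi_v$ with bounded norm. Set
\[
\tau_u(\phi):=\frac1N\sum_vG_{vu}\phi(\xi_v).
\]
Averaging over $x$, where the irregular vertices contribute $\Op(1/N)$, we get
\begin{equation}\label{mu1}
\mu_1(\phi)=\sE\phi(S_1)+\sF(\phi)+\Op\Big(\Gamma+\frac1N\sum_u\|\tau_u\|\Big).
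\end{equation}

\emph{Step 3: the off-diagonal term.} Let $x\ne u$ be regular. In $\E_x[G_{xu}\phi(\xi_x)]$ we insert the second identity of \eqref{schur} and replace $\xi_x$ by $s_x$. By the Cauchy--Schwarz inequality the error is $\Op(\Gamma)$. Using \eqref{couple} and replacing $G^x$ by $G$, we obtain
\[
\E_x[G_{xu}\phi(\xi_x)]=-\sqrt d\,\tau_u(\mathcal L\phi)+\Op\big(\Gamma+\sqrt\Gamma\,|G_{xu}|\big),\qquad\mathcal L\phi(\xi):=\sE\big[\one_1(g\phi)(S_1+g(\xi)/d)\big].
\]
Averaging over $x$ gives
\[
\tau_u(\phi)+\sqrt d\,\tau_u(\mathcal L\phi)=\Op(\mathcal E_u),\qquad\mathcal E_u:=\Gamma+\|\sT_u\| .
\]
The test function $\mathcal L\phi$ is within $O(1/d)$ of a bounded constant. For $\phi=1$ this constant is $m+o(1)$ by \eqref{St}, and $|m|\asymp1$. The choice $\phi=1$ therefore gives
\[
\sqrt d\,|\tau_u(1)|\lesssim d^{-1/2}\|\tau_u\|+\Op(\mathcal E_u).
\]
For general $\phi$ we get $\|\tau_u\|\lesssim\sqrt d\,|\tau_u(1)|+d^{-1/2}\|\tau_u\|+\Op(\mathcal E_u)$. Hence $\|\tau_u\|\pl\mathcal E_u$, and the error in \eqref{mu1} is $\Op(\mathcal E)$.

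\emph{Step 4: contraction.} Differentiating the intensity and the centring of $S_t$ gives
\[
\frac{\mathrm d}{\mathrm dt}\sE\phi(S_t)=d\int\sE\Big[\phi\Big(S_t+\frac{g(\xi)}d\Big)-\phi(S_t)-\nabla\phi(S_t)\cdot\frac{g(\xi)}d\Big]\nu(\mathrm d\xi).
\]
By \eqref{St} we may insert $\one_t$, after which the cutoff $\chi$ plays no role. Together with \eqref{mu0} and \eqref{mu1}, this yields
\begin{equation}\label{nu}
\nu(\phi)=\sF(\phi)+\nu(\mathcal K\phi)+\Op(\mathcal E),
\end{equation}
where
\[
\mathcal K\phi(\xi):=\frac{g(\xi)^2}d\int_0^1\!\!\int_0^1(1-s)\,\sE\Big[\one_t\,\phi''\Big(S_t+\frac{s\,g(\xi)}d\Big)\Big]\dd s\dd t .
\]
We have $\|\mathcal K\phi\|\lesssim1/d$, so that $\|\nu\|\lesssim\|\sF\|+\Op(\mathcal E)$. Taking $\phi=g$ in \eqref{nu} proves the first claim.

Now let $\phi$ be real, and write $\mathcal K\phi=\psi_1+\ii\psi_2$ with real test functions $\psi_1,\psi_2$. Conjugating the Taylor coefficients of $\mathcal K\phi$ amounts to conjugating $S_t$ and $m$. Hence $\|\psi_1\|\lesssim1/d$, and $\|\psi_2\|\lesssim I$ by \eqref{St}. The imaginary part of \eqref{nu} gives $\|\im\nu\|\lesssim\|\im\sF\|+I\|\nu\|+\Op(\mathcal E)$. Since $g$ is within $O(I)$ of a real test function, the second claim follows.
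\end{proof}

By Cauchy's estimates, $\|\sF\|\le\sum_k(1-2\eps)^{-k}|\sF(\xi^k)|$, and likewise for $\|\im\sF\|$ and $\|\sT_u\|$. The bounds in the next two sections depend on $\phi$ only through its supremum over $|\xi|\le1-5\eps/2$. They are therefore summable over the monomials $\xi^k$. So to estimate these norms in $L^2$, it suffices to treat one deterministic $\phi$.

\section{Proof of Propositions \ref{prop:weak} and \ref{prop:im}}\label{sec:cut}

\subsection{Averaging with a cutoff}
For each family $Y_x$ below and $y\ne x$, let $Y_x^y$ be the same quantity in the graph without $y$. We put $Y_x^x:=0$.

\begin{lemma}\label{lem:diff}
Let $z\in\bS$. With very high probability,
\[
\frac1N\sum_x\big(|Y_x|^2+\E_x|Y_x|^2\big)\pl a^2,\qquad\frac1{N^2}\sum_{x,y}|Y_x-Y_x^y|^2\pl b^2
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $Y_x=\phi(\xi_x)$, $a=1$, $b=\sqrt\Gamma$;
\item[(ii)] $Y_x=\im\phi(\xi_x)$ with $\phi$ real, $a=I$, $b=I\sqrt\Gamma$;
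\item[(iii)] $Y_x=G_{xu}\phi(\xi_x)$, $a=\sqrt\Gamma$, $b=\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{schur} and Lemmas \ref{lem:deg} and \ref{lem:ward}, using $|\im\xi_x|\pl I$. In the second, the terms with $y=x$, with irregular $y$, or with $y=u$ in case (iii), contribute $\Op(a^2/N)$, and $a^2/N\lesssim b^2$. For the other terms, \eqref{schur} gives
\[
\phi(\xi_x)-\phi(\xi_x^y)=\frac{\phi(\xi_x)-\phi(\xi_x^y)}{\xi_x-\xi_x^y}\cdot\frac{G_{xy}^2}{G_{xx}G^y_{xx}G_{yy}}\,.
\]
In case (ii), each factor on the right has imaginary part $\Op(I)$. So in the three cases $|Y_x-Y_x^y|$ is $\Op(|G_{xy}|)$, $\Op(I|G_{xy}|)$ and $\Op(|G_{xy}|(|G_{yu}|+|G_{xu}|))$ respectively. Lemma \ref{lem:ward} concludes the proof.
\end{proof}

Lemmas \ref{lem:avg} and \ref{lem:diff}(iii) show that, once Proposition \ref{prop:weak} is proved,
\begin{equation}\label{T}
\|\sT\|_2\pl\Upsilon .
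\end{equation}
We also need a version localized in the value of $\uG$. For deterministic $u\in\mathbb C$ and $r\ge1/N$, both bounded, set
\[
\Omega_t:=\{|\uG-u|\le tr\},\qquad\sI:=|\im u|+r+\im m+\vartheta,\qquad\varpi:=\frac{\sI\vartheta}r .
\]

\begin{lemma}\label{lem:cut}
Suppose that $z\in\bS$ and $\varpi\le N^{-1/10}$. For fixed $1\le t<t'\le2$ and $D>0$,
\[
\|\one_{\Omega_t}P\|_2+\frac1{\sI}\|\one_{\Omega_t}\im P\|_2\pl\big(\varpi+\sqrt{\sI\vartheta}\big)\P(\Omega_{t'})^{1/2}+N^{-D}.
\]
\end{lemma}
\begin{proof}
Let $W$ be a Lipschitz function of $|\uG-u|/r$ with values in $[0,1]$, equal to $1$ on $\Omega_t$ and to $0$ outside $\Omega_{(t+t')/2}$. By Lemma \ref{lem:ward}, $|\uG-\uG^y|\pl\vartheta\min\{I,I^y\}$. If $W$ or $W^y$ is nonzero, this is $\Op(\varpi r)$. Hence, with very high probability,
\[
|W-W^y|\pl\varpi\one_{\Omega_{t'}},\qquad W^y\le\one_{\Omega_{t'}}.
\]
The same bounds hold if the edges at $y$ are resampled rather than deleted. Up to a negligible error, it follows that
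\[
WQ_xY_x=Q_x(WY_x)+\Op\big(\varpi\one_{\Omega_{t'}}\E_x|Y_x|\big).
\]
We apply Lemma \ref{lem:avg} to $WY_x$, using
\[
|WY_x-W^yY_x^y|\le|W-W^y||Y_x|+W^y|Y_x-Y_x^y| .
\]
On $\Omega_2$ we have $I\le2\sI$ and $\Gamma\le2\sI\vartheta$. Let $a,b$ be as in Lemma \ref{lem:diff}, with $I$ and $\Gamma$ replaced by $\sI$ and $\sI\vartheta$. We obtain
\[
\Big\|\frac WN\sum_xQ_xY_x\Big\|_2\pl(b+a\varpi)\P(\Omega_{t'})^{1/2}+N^{-D}.
\]
In case (i), $b+a\varpi=\varpi+\sqrt{\sI\vartheta}$. In cases (ii) and (iii), $b+a\varpi\lesssim\sI(\varpi+\sqrt{\sI\vartheta})$, because $\vartheta\le\min\{\sI,\varpi\}$. Proposition \ref{prop:sce} now gives the claim.
\end{proof}

\subsection{Conclusion}
In both proofs below we derive, for fixed $t<t'$ and every $D$,
\begin{equation}\label{iter}
\P(\Omega_t)\le N^{-1/100}\,\P(\Omega_{t'})+N^{-D}.
\end{equation}
Iterating this along a fine partition of $[1,2]$ shows that $\Omega_1$ fails with very high probability.

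\begin{proof}[Proof of Proposition \ref{prop:weak}]
Let $|u-m|\le\eps/16$ and $|J(z+u)-z|\ge N^{-1/8}$, and take $r=N^{-1/6}$. Then $|P|\gtrsim N^{-1/8}$ on $\Omega_2$, while $\varpi+\sqrt{\sI\vartheta}\lesssim N^{-1/6}$. So Lemma \ref{lem:cut} gives \eqref{iter}. The function $\uG$ is $N^2$-Lipschitz. A union bound over an $N^{-10}$-net in the set of such pairs $(z,u)$ shows that, with very high probability, $|P|\le N^{-1/8}$ on all of $\bS$. The claim follows from \eqref{stab}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:im}]
Let $(z,u)$ be a pair with $|u-m|\le\eps/16$ such that the value $\uG=u$ would violate the claim. With $\omega:=|J'(z+u)|$ this means
\[
\omega\ge N^{-3/10},\qquad\frac{8\eta}\omega+\frac\vartheta2<\im u\le c\,\omega .
\]
Take $r=\im u/4$. Since $|E|\ge2+\frac1{2d}$, we have $\im m\lesssim\sqrt d\,\eta$. Thus $\sI\pl\im u$ and $\varpi\pl\vartheta$. As $\vartheta\le N^{-1/3}\le N^{-1/30}\omega$, we get
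\[
\varpi+\sqrt{\sI\vartheta}\pl N^{-1/60}\omega .
\]
On the other hand, $J$ is real on the real axis, so that $\im J(\zeta)=\im\zeta\,(J'(\zeta)+O(\im\zeta))$. For small $c$ we therefore have on $\Omega_2$
\[
|\im P|\ge\tfrac14\,\omega\im u-\eta\ge\tfrac18\,\omega\im u .
\]
Lemma \ref{lem:cut} again gives \eqref{iter}, and the same net argument completes the proof.
\end{proof}

\section{Proof of Proposition \ref{prop:exp}}\label{sec:exp}

We abbreviate $a:=m_0(z)$ and define
\[
\omega_x:=\beta_x^2+\frac1d\sum_v\cA_{xv}\beta_v^x,\qquad\cZ_2:=\frac1N\sum_xQ_x\omega_x .
\]
We have $N^{-1}\sum_xQ_x\beta_x=\cZ+1/N$. Expanding in the centred entries gives
\begin{equation}\label{Z2}
\cZ_2=\frac2{Nd^2}\sum_{x,u,v\text{ distinct}}(\cA_{xu}-p)(\cA_{xv}-p)+O\Big(\frac{|\cZ|+1/N}d\Big).
\end{equation}
By orthogonality, $\|\cZ_2\|_2\lesssim\sigma$. Our main task is to apply Lemma \ref{lem:avg} to
\[
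Y_x:=G_{xx}-a^3\beta_x-a^5\omega_x .
\]

\subsection{The expansion of one entry}
We write $O_\ell(\cdot)$ for a bound in $L^\ell$. Let
\[
t_x:=s_x+m-a=a\beta_x+\frac1d\sum_v\cA_{xv}(G^x_{vv}-a).
\]
By Proposition \ref{prop:weak}, we may replace $\cA_{xv}$ by $\cA_{xv}-p$ in the last sum, with error $O(N^{-1/16})$. For variables $f_v$ independent of the edges at $x$, and fixed $\ell\ge2$, Rosenthal's inequality gives
\begin{equation}\label{ros}
\Big\|\frac1d\sum_v(\cA_{xv}-p)f_v\Big\|_\ell\lesssim d^{-1/2}\max_v\|f_v\|_\ell .
\end{equation}
In particular $t_x=O_\ell(d^{-1/2})$.

Let $a_1:=-1/(z+a)$, so that $a_1=a+O(1/d)$ by \eqref{J}. For regular $x$ we have $G_{xx}=-1/(z+a+t_x+q_x)$. By Lemmas \ref{lem:deg} and \ref{lem:ward}, the term $q_x$ and the event that $x$ is irregular contribute $O_8(d^{-2})$. Hence
\[
G_{xx}=a_1+a_1^2t_x+a_1^3t_x^2+O(|t_x|^3)+O_8(d^{-2}).
\]
This gives the first of the following three estimates. Each further one follows by inserting its predecessor, for $G^x_{vv}$, into $t_x$ and using \eqref{ros}:
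\begin{equation}\label{onept}
G_{xx}=a+O_8(d^{-1/2}),\qquad G_{xx}=a+a^3\beta_x+O_4(d^{-1}),\qquad Y_x=a_1+O_2(d^{-3/2}).
\end{equation}
The second estimate is the last claim of Proposition \ref{prop:exp}.

\subsection{The effect of deleting a vertex}
For $x\ne y$ let $h_{xy}:=G_{xx}-G^y_{xx}$. We write $X=O_*(t)$ to mean
\[
\|X\|_2\lesssim tN^{-1/2}+\Op(\Upsilon).
\]
By exchangeability, $L^2$ norms can be computed by averaging over the vertex labels. Let $\mathcal R$ be the event that $x$ and $y$ are both regular. By \eqref{schur} and Lemmas \ref{lem:deg} and \ref{lem:ward}, we have $\one_{\mathcal R^c}h_{xy}=O_*(0)$. The same holds for any bounded variable that vanishes unless $x$ and $y$ are at distance at most two.

On $\mathcal R$, subtracting the Schur complement formulas for $G_{xx}$ and $G_{xx}^y$ gives
\[
h_{xy}=\frac{G_{xx}G^y_{xx}}{d\,G^x_{yy}}\Big(\sum_v\cA_{xv}G^x_{vy}\Big)^2 .
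\]
The cross terms in the square are $O_*(0)$. Indeed, by Cauchy--Schwarz their second moment under $\E_x$ is $\Op((N^{-1}\sum_v|G^x_{vy}|^2)^2)$. Therefore
\begin{equation}\label{rec}
h_{xy}=\one_{\mathcal R}\frac{G_{xx}G^y_{xx}}d\Big(\cA_{xy}G^x_{yy}+\sum_{v\ne y}\cA_{xv}h^x_{vy}\Big)+O_*(0).
\end{equation}

Let $f_v$ be independent of the edges at $x$, with $N^{-1}\sum_v|f_v|\pl\Upsilon$ with very high probability. Expanding the square, we find
\begin{equation}\label{sum}
\Big\|\frac1d\sum_v\cA_{xv}|f_v|\Big\|_2\le d^{-1/2}\max_v\|f_v\|_2+\Op(\Upsilon).
\end{equation}
If the sum is multiplied by $|t_x|+1/d$, the first term on the right gains a further factor $O(d^{-1/2})$. This is because $\E_x[|t_x|^2\,|\,\cA_{xv}=1]\lesssim1/d$ with very high probability. By Lemma \ref{lem:ward}, these bounds apply to $f_v=h^x_{vy}$.

On $\mathcal R$ we have $|h^x_{vy}|\asymp|G^x_{vy}|^2\lesssim|h_{vy}|+|G_{vx}||G_{xy}|$. Lemmas \ref{lem:deg} and \ref{lem:ward} then give $\|h^x_{vy}\|_2\lesssim\|h_{vy}\|_2+\Op(\Upsilon)$. So \eqref{rec} and \eqref{sum} imply
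\[
\|h_{xy}\|_2\lesssim(Nd)^{-1/2}+d^{-1/2}\|h_{xy}\|_2+\Op(\Upsilon),
\]
and hence
\begin{equation}\label{h1}
h_{xy}=O_*(d^{-1/2}).
\end{equation}

We now refine \eqref{rec}. On $\mathcal R$, Proposition \ref{prop:apriori} gives $G_{xx}=G^y_{xx}+O(1/d)$ and $|G_{xx}G^y_{xx}-a^2|\lesssim|t_x|+1/d$. By \eqref{onept},
\[
(G^y_{xx})^2G^x_{yy}=a^3+a^5(2\beta_x^y+\beta_y^x)+O_2(1/d),
\]
and the remainder here is independent of $\cA_{xy}$. Using \eqref{h1} and the improved form of \eqref{sum}, we get
\begin{equation}\label{h2}
h_{xy}=\frac{\cA_{xy}}d\big(a^3+a^5(2\beta_x^y+\beta_y^x)\big)+\one_{\mathcal R}\frac{a^2}d\sum_{v\ne y}\cA_{xv}h^x_{vy}+O_*(d^{-3/2}).
\end{equation}
In particular $h_{xy}=a^3\cA_{xy}/d+O_*(d^{-1})$. We apply this to $h^x_{vy}$, and use \eqref{sum} with $f_v=h^x_{vy}-a^3\cA_{vy}/d$. The second term of \eqref{h2} becomes $a^5d^{-2}\sum_{v\ne y}\cA_{xv}\cA_{vy}+O_*(d^{-3/2})$. On the other hand,
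\[
\beta_x-\beta_x^y=\frac{\cA_{xy}}d,\qquad\omega_x-\omega_x^y=\frac{\cA_{xy}}d\Big(2\beta_x^y+\beta_y^x+\frac1d\Big)+\frac1{d^2}\sum_{v\ne y}\cA_{xv}\cA_{vy}.
\]
Comparing these expressions, we conclude that
\begin{equation}\label{h3}
Y_x-Y_x^y=O_*(d^{-3/2}).
\end{equation}

\subsection{Conclusion}
We apply Lemma \ref{lem:avg} twice, taking the variable $Y^x_x$ of that lemma to be a suitable constant. For $\phi(\xi_x)$, the estimates \eqref{onept} and \eqref{h1} give $\|\sF\|=O_*(d^{-1/2})$. For $Y_x$, the estimates \eqref{onept} and \eqref{h3} give
\[
\sF(g)=a^3\cZ+a^5\cZ_2+O_*(d^{-3/2}).
\]
Together with Proposition \ref{prop:sce} and \eqref{T}, this shows that $R=O_*(d^{-3/2})$, as claimed. \qed

\section{Proof of Proposition \ref{prop:apriori}}\label{sec:apriori}

Fix a large $D$ and a small $\eps_1\in(0,\eps/4)$. We shall choose constants $\eps_2$, $\eps_3$ and $k$, in this order. Let $G^{(U)}$ be the Green's function of $H$ with the vertices of $U$ removed, extended by $m$ as before. Let $\mathcal N_x$ be the set of good neighbours of $x$. Denote by $\Xi(z)$ the event that all entries of all $G^{(U)}$ with $|U|\le k$ are bounded by $1/\eps$. In Steps 1 and 2 we fix $z\in\bS_0$, and the statements hold on $\Xi(z)$ outside an event of probability $O(N^{-D})$.

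\emph{Step 1: sums over a neighbourhood.} We claim that for all good $x\ne y$,
\begin{equation}\label{nb1}
\sum_{u\ne v\in\mathcal N_x}|G^{(x)}_{uv}|\lesssim1,\qquad\sum_{v\in\mathcal N_x}|G^{(x)}_{vy}|\lesssim1,
\end{equation}
and that, if $\eps_2$ is small enough,
\begin{equation}\label{nb2}
\frac1N\sum_v|G^{(x)}_{vv}-m|\le\eps_2\quad\Longrightarrow\quad\frac1d\sum_{v\in\mathcal N_x}|G^{(x)}_{vv}-m|\le\eps_1 .
\end{equation}
By Lemma \ref{lem:deg}, $\cB$ and $\cB^x$ differ in at most $K=K(D)$ vertices. So $G^{(x)}$ is one of at most $N^{K+1}$ Green's functions $B$ that are determined by the graph without $x$. It suffices to prove the claims for a single deterministic $B$ with entries bounded by $1/\eps$, with failure probability $N^{-D-K-3}$. Then \eqref{nb2} follows from \eqref{chernoff}.

For \eqref{nb1}, call a pair $u\ne v$ \emph{heavy} if $|B_{uv}|>d^{-2}$. By the Ward identity, each vertex has at most $d^4/(\eps\eta)\le N^{1-6\delta}/\eps$ heavy partners. The probability that $x$ is adjacent to $l$ heavy partners of a given vertex is thus at most $(N^{-5\delta}/\eps)^l$. The probability that it is adjacent to both ends of $l$ disjoint heavy pairs is at most $(N^{-4\delta}/\eps)^l$. Taking $l$ to be a large constant, we see that each sum in \eqref{nb1} contains $O(1)$ heavy terms. The other terms contribute $O(1)$, since $D_x\lesssim d$.

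By the Schur complement formula, \eqref{nb1} gives $|G_{xx}|\gtrsim1$, the bound $|G_{xy}|\lesssim d^{-1/2}$, and $|q_x|\lesssim1/d$ for regular $x$. It follows that $G^{(U)}_{uv}=G_{uv}+O(1/d)$ for $|U|\le k$ and $u,v\notin U$, and that for good $x$
\begin{equation}\label{xi}
\xi_x=\frac1d\sum_{v\in\mathcal N_x}G_{vv}-m+O(1/d).
\end{equation}

\emph{Step 2: most vertices are typical.} Call $x$ \emph{typical} if it is regular and $|\xi_x-(\uG-m)|\le\eps_3$. Suppose that $U$ consists of $k$ regular vertices, none of which is typical. Then $G^{(U)}=G^U$, and \eqref{xi} shows that
\[
\Big|\frac1d\sum_{v\notin U}(\cA_{xv}-p)G^U_{vv}\Big|\ge\frac{\eps_3}2\qquad\text{for all }x\in U .
\]
Given the graph without $U$, these $k$ events are independent. If the entries of $G^U$ are bounded by $1/\eps$, then by Bernstein's inequality each has probability at most $N^{-c'}$. Here $c'>0$ depends only on $\eps$ and $\eps_3$. The expected number of such sets $U$ is therefore at most $N^{k(1-c')}$. We choose $k>D/c'$. By Markov's inequality and Lemma \ref{lem:deg}, all but $\eps_3N$ vertices are typical.

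For good $x$ we have $1+(z+\uG)G_{xx}=(\uG-m-\xi_x)G_{xx}$. Averaging over $x$ gives
\begin{equation}\label{quad}
|(\uG-m)(\uG-1/m)|=|1+z\uG+\uG^2|\le\omega^2,\qquad\omega^2:=C\eps_3,
\end{equation}
where $C$ does not depend on $\eps_3$ or $D$.

\emph{Step 3: bootstrapping.} Fix $E$, and decrease $\eta$ from $10$ in steps of $N^{-10}$. At the first point $\Xi$ holds trivially, and \eqref{quad} gives $|\uG-m|\le\omega$. Suppose that $\Xi$ holds at the current point. The quantity $|m-1/m|=|z^2-4|^{1/2}$ decreases with $\eta$. While it exceeds $4\omega$, continuity and \eqref{quad} preserve the bound $|\uG-m|\le\omega$. Afterwards \eqref{quad} alone gives $|\uG-m|\le5\omega$.

By Step 2 we get $N^{-1}\sum_x|\xi_x|\lesssim\sqrt{\eps_3}$. Since $G_{xx}-m=mG_{xx}\xi_x$, the hypothesis of \eqref{nb2} holds if $\eps_3$ is small enough. As $|\mathcal N_x|=D_x-O(1)$, we deduce from \eqref{xi} that for all good $x$
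\[
|\xi_x|\le|\beta_x|+2\eps_1\le1-7\eps .
\]
Hence $|G_{xx}|\le1/(7\eps)$. By Step 1, all entries of the $G^{(U)}$ are bounded by $1/(2\eps)$, so that $\Xi$ holds at the next point as well. A union bound over a grid in $\bS_0$, and continuity, complete the proof, because $D$ is arbitrary and $\eps_3$ can be taken arbitrarily small. \qed

\appendix
\section{Proof of Lemmas \ref{lem:fix} and \ref{lem:rho}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:fix}]
The norm of $\mathcal H$ is the $L^2$ norm of the angular derivative on $|w|=1+\eps$, and $\sup|s|\le2\|s\|$. For $s\in\mathcal C$ we have $|ws|\le1-5\eps$. By the product rule, $s\mapsto-w/(1+ws)$ is therefore a bounded Lipschitz map from $\mathcal C$ to $\mathcal H$. The projection $\Pi$ is $1$-Lipschitz. For centred Poisson sums built from a coupled pair $(\sg,\sg')$,
\[
\E\|\sS-\sS'\|^2=\frac1d\,\E\|\sg-\sg'\|^2 .
\]
So the right-hand side of \eqref{rde} defines a contraction in the $2$-Wasserstein metric, and it has a fixed point. Since $\E\|\sS\|^2\lesssim1/d$, we have $\E\|\sg+w\|^2\lesssim1/d$. Next,
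\[
\|\sS+(\mathsf D/d-1)w\|\le\frac1d\sum_{j\le\mathsf D}\|\sg_j+w\|+O(d^{-1/2}).
\]
By \eqref{chernoff}, the right-hand side is at most $\eps/2$ outside an event of probability $\e^{-d}$. If in addition $|\mathsf D/d-1|\le1-8\eps$, then $\sS\in\mathcal C$. Hence $\P(\sS\notin\mathcal C)\le\e^{-cd}$, and by \eqref{tail} this probability is also $\Op(1/N)$.

Finally, for $\sS\in\mathcal C$ the right-hand side of \eqref{rde} is $-w+w^2\sS-w^3\sS^2+w^4\sS^3+O(|\sS|^4)$. We have $\E\sS=0$ and $\E\sS^2=\E\sg^2/d=w^2/d+O(d^{-2})$, while $\E\sS^3$ and $\E|\sS|^4$ are $O(d^{-2})$. This gives \eqref{J}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rho}]
Write $w=1/\zeta$ and $M(\zeta)=-f(w)$. Then $f(w)=w+O(1/d)$ and $f'(0)=1$. We have
\[
\im J(\zeta)=(1-B(w))\im\zeta,\qquad B(w):=|w|^2\,\frac{f(w)-f(\bar w)}{w-\bar w}\,.
\]
The last quotient is real, and equals $1+O(1/d)$ in $C^3$ on $|w|\le1+\eps/2$. So $\{B=1\}$ is a curve $\zeta=r(t)\e^{\ii t}$, where $r$ is even and $r=1+O(1/d)$ in $C^2$. It passes through $\pm\zeta_*$, and $J$ is real on it.

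Consider the part of the upper half-plane outside this curve. The function $J$ maps it properly to the upper half-plane, and the degree is one because $J(\zeta)\sim\zeta$ at infinity. Let $\zeta_0(z)$ be the inverse map, and $m_0:=\zeta_0-z=M(\zeta_0)$. Then $\im m_0=B\im\zeta_0>0$ and $m_0\sim-1/z$. So $m_0$ is the Stieltjes transform of a probability measure $\varrho$, which is symmetric since $M$ is odd.

The density of $\varrho$ at $E(t):=J(r(t)\e^{\ii t})$, $t\in[0,\pi]$, is $r(t)\sin t/\pi$, and it vanishes outside $[-L,L]$. The function $E(t)-2\cos t$ is even, periodic and $O(1/d)$ in $C^2$. Hence $E'(t)=-2\sin t\,(1+O(1/d))$. This gives the claims on the density and on $\gamma_i$.

By \eqref{J}, $(\zeta_0+1/m)(\zeta_0+m)=O(1/d)$, and $m_0-m=\zeta_0+1/m$. Suppose that the second factor is $O(d^{-1/2})$. We have $\im\zeta_0>0>\im(-m)$, $|\zeta_0|\ge1-O(1/d)$ and $|m|\le1$. So $\zeta_0$ and $-m$ both lie within $O(d^{-1/2})$ of $1$ or of $-1$, and the first factor is $O(d^{-1/2})$ as well. Thus $|m_0-m|\lesssim d^{-1/2}$ in all cases. The zeros $\pm\zeta_*$ of $J'$ are simple, and by Rouch\'e's theorem the double zero $\pm\zeta_*$ is the only zero of $J\mp L$ in $|\zeta|\ge1-\eps/2$. This gives $\omega:=|J'(\zeta_0)|\asymp\sqrt{\kappa+\eta}$.

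It remains to prove \eqref{stab}. Let $\Lambda:=|u-m_0|$. Since $|J''(\zeta_0)|\asymp1$ and $\Lambda\le c$, Taylor's formula gives
\[
\Lambda^2\lesssim\varphi+\omega\Lambda,\qquad\omega\Lambda\le\varphi+C\Lambda^2 .
\]
The first inequality proves \eqref{stab} where $\varphi\ge c'(\kappa+\eta)$, for a small constant $c'$. The remaining values of $\eta$, if any, form an interval ending at $\eta_1$. On this interval the second inequality leaves two separated alternatives, $\Lambda\le2\varphi/\omega$ and $\Lambda\ge\omega/(2C)$. The first holds at $\eta_1$ if $c$ is small, and hence on the whole interval by continuity.
\end{proof}

\end{document}
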